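# Smooth closing lemmas in two degrees of freedom: arbitrary energy surfaces in $\mathbb R^4$ and geodesic flows on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the closed characteristics of a $C^\infty$-generic closed hypersurface in $\mathbb R^4$ are dense and equidistributed. No contact-type or stability hypothesis is made, so this proves the four-dimensional case of a conjecture of Fish and Hofer. We also prove the $C^\infty$ closing lemma for Riemannian geodesic flows on closed surfaces: for a generic metric, closed geodesics are dense in the unit tangent bundle. Periodic orbits are likewise dense for mechanical systems with a generic potential and for geodesic flows of generic surfaces in $\mathbb R^3$.

## 1. Introduction

Poincaré asked whether the periodic orbits of a typical Hamiltonian system are dense in phase space. Throughout, *generic* means belonging to a residual set in the $C^\infty$ topology (the Whitney topology for functions on $\mathbb R^4$).

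### Previous results

Pugh and Robinson [PR] proved the closing lemma for $C^2$-small perturbations of a Hamiltonian. Herman [He] showed that the smooth version fails for certain symplectic forms on $T^4$. Irie proved generic density [I1] and equidistribution [I2] for three-dimensional Reeb flows, using the Weyl law for embedded contact homology (ECH) [CGHR]. Smooth closing lemmas for area-preserving surface maps followed [AI, CGPZ, EH]. Two basic problems in two degrees of freedom remained open.

*Arbitrary energy surfaces.* Fish and Hofer [FH, Conjecture 1] conjectured that a generic perturbation of any closed hypersurface in $\mathbb R^{2n}$ has dense closed characteristics. In $\mathbb R^4$ this was known near hypersurfaces of contact type [I1]. Cardona, Edtmair and Prasad [CEP] recently proved that rational *stable* hypersurfaces in symplectic four-manifolds can be approximated by hypersurfaces with equidistributed closed characteristics. For generic Hamiltonians on $\mathbb R^4$, Prasad [P] found infinitely many closed orbits on almost every compact regular level.

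*Geodesic flows.* The closing problem within the class of Riemannian metrics is raised in [PR, §10] and in the last remark of [I1]. Rifford [R] solved it for $C^1$-small perturbations of the metric. Irie's survey [I3, §3.3] records that even the $C^2$ case was unknown. For generic metrics on a surface, closed geodesics were known to be dense [I1] and equidistributed [LL] *in the surface*, which does not give density of their directions. Density in phase space was known for Finsler perturbations [Ch].

### New results

Following [CEP], the closed characteristics of a hypersurface $Y$ are *equidistributed* if some sequence of finite positive combinations of them converges, as currents, to $\beta\mapsto\int_Y\beta\wedge\omega$. This implies that their union is dense.

**Theorem A.** *Let $Y$ be any closed connected hypersurface in the standard symplectic $\mathbb R^4$ or $\mathbb{CP}^2$, and let $I\times Y$ be a tubular neighbourhood, with $I$ an open interval. For generic $\varphi\in C^\infty(Y,I)$, the closed characteristics of the graph of $\varphi$ are equidistributed. For a generic proper Hamiltonian on $\mathbb R^4$, periodic orbits are dense in $\mathbb R^4$.*

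Let $\Sigma$ be a closed connected surface, not necessarily orientable.

**Theorem B.** *For every Riemannian metric $g$ on $\Sigma$ and every tangent vector $v\ne0$, there are metrics arbitrarily $C^\infty$-close to $g$ for which the geodesic with initial velocity $v$ is closed. For a generic metric, and for a generic metric in any given conformal class, the periodic orbits of the geodesic flow are dense in the unit tangent bundle.*

**Theorem C.** *Fix a metric on $\Sigma$ and $E\in\mathbb R$. For a generic potential $V\in C^\infty(\Sigma)$, the periodic orbits of $H=\frac12|p|^2+V(q)$ are dense in $T^*\Sigma$, and those of energy $E$ are dense in $H^{-1}(E)$.*

**Theorem D.** *For a generic immersion $\Sigma\to\mathbb R^3$, closed geodesics are dense in the unit tangent bundle. In particular this holds for generic embedded surfaces and generic convex surfaces of positive curvature.*

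We make no claim in higher dimensions, and Theorems B–D do not assert equidistribution.

### Method

All four proofs use a volume principle: *a deformation of an energy surface that increases the enclosed volume must, at some moment, increase the action of a periodic orbit.*

For Theorem A the difficulty is to prove this principle without a contact form. We use plane curves of high degree crossing a long, slowly varying neck, as in [P], and a ball-packing bound for curves through many points, as in [Hu]. The new step is to deform the hypersurface backwards along the neck, so that the natural closed 2-form need not tame the almost complex structure. We recover compactness by letting the curve itself select where this deformation happens.

For Theorems B–D the principle follows from [CGHR]. The difficulty is that a change of metric affects all directions over a point. We use a rapidly oscillating perturbation. Away from the directions tangent to its wave fronts, its first-order effect is negligible and its second-order effect has a definite sign. This is the classical ponderomotive effect. The sign forces a periodic orbit to be nearly tangent to a wave front.

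Our conventions are $\omega=dp\wedge dq$, $\omega(\cdot,X_H)=dH$, and $\operatorname{vol}=\int\omega^2/2$.

## 2. Making a periodic orbit persistent

A nonconstant periodic orbit $\gamma$ is *nondegenerate* if its linearized first return map on $\mathcal N=\ker dH/\langle X_H\rangle$ does not have eigenvalue $1$. Such an orbit persists, at the same energy, under small perturbations of $H$. The following is a version of Krein's classical argument.

**Lemma 2.1.** *Suppose that $Q$ and $dQ$ vanish along $\gamma$, and that $\operatorname{Hess}Q\ge0$ there. Suppose that no nonzero solution of the linearized flow in $\mathcal N$ lies in $\ker\operatorname{Hess}Q$ at all times. If $H_s$ has the same 2-jet along $\gamma$ as $H+sQ$, then $\gamma$ is a nondegenerate orbit of $H_s$ for all small $s\neq0$.*

*Proof.* The orbit and the bundle $\mathcal N$ do not depend on $s$, and $\operatorname{Hess}Q$ descends to $\mathcal N$. The linearized equation is affine in $s$, so its return map $P(s)$ is an entire function of $s$. A complex solution $\zeta$ satisfies
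$$\tfrac{d}{dt}\,\omega(\zeta,\bar\zeta)=(\bar s-s)\operatorname{Hess}Q(\zeta,\bar\zeta).$$
If $s=i$ and $\zeta$ is periodic, integration shows that $\zeta\in\ker\operatorname{Hess}Q$ at all times. Then $\zeta$ solves the unperturbed equation, so $\zeta=0$. Thus $\det(P(s)-1)$ is not identically zero, and its zeros are isolated. ∎

We use two choices of $Q$.

**(a)** For general Hamiltonians, take $Q$ with positive definite Hessian on $\mathcal N$.

**(b)** For $H=\frac12|p|^2+V$, we can take $Q$ to be a potential. Near the projection of a point of $\gamma$ with $p\ne0$, the projected orbit consists of finitely many arcs through that projection. Two tangent arcs coincide, by conservation of energy and reversibility. So arbitrarily nearby there is a disc in which the projected orbit is a single arc $\{y=0\}$. Take $Q=by^2$, where $b\ge0$ is supported in this disc and is not identically zero on the arc. A linearized solution in $\ker\operatorname{Hess}Q$ has $\delta y=\delta\dot y=0$ on an interval. These are coordinates on $\mathcal N$, so the solution vanishes.

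## 3. Arbitrary energy surfaces

### 3.1. The volume principle

Let $X=\mathbb{CP}^2$, with lines of area $1$, so that $\operatorname{vol}X=1/2$. Let $I\times Y\subset X$ be a tubular neighbourhood of a closed connected hypersurface, with coordinate $r\in I$ and $0\in I$. For $\varphi\in C^\infty(Y,I)$, let $\iota_\varphi(y)=(\varphi(y),y)$. The graph of $\varphi$ separates $X$. Let $X_\varphi$ be the closed region on the side $r\le\varphi$. Put
$$\omega_\varphi=\iota_\varphi^*\omega,\qquad \alpha_\varphi=\iota_\varphi^*\big(\omega(\partial_r,\cdot)\big).$$
Then $\alpha_\varphi\wedge\omega_\varphi$ is a volume form, which we use to orient $Y$. Define $R_\varphi$ by $\omega_\varphi(R_\varphi,\cdot)=0$ and $\alpha_\varphi(R_\varphi)=1$. It is the Hamiltonian vector field of $r-\varphi(y)$ on the graph.

**Proposition 3.1.** *Let $f\in C^\infty(Y)$ and $\delta>0$. Suppose that, for all $(e,t)\in[0,\delta]\times[0,1]$, the function $e+tf$ takes values in $I$ and*
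$$\int_\gamma f\,\alpha_{e+tf}\le0\quad\text{for every periodic orbit }\gamma\text{ of }R_{e+tf}.\tag{1}$$
*Then $\operatorname{vol}X_f\le\operatorname{vol}X_0$.*

A *$J$-cycle* is a finite sum $C=\sum m_iC_i$ of distinct simple, closed, connected $J$-holomorphic curves with positive integer multiplicities. We use the following standard facts. The first three do not require a symplectic form taming $J$.

* **Compactness** [F, Theorem A]. Consider a smoothly convergent sequence of almost Hermitian structures on a compact manifold. Take compact holomorphic curves, possibly disconnected, with no constant components, with bounded area and genus, and with boundary in the boundary of the manifold. After trimming arbitrarily near that boundary, a subsequence Gromov converges.
* **Intersections** [MS, Appendix E]. In dimension four, distinct simple curves intersect positively. For $J$ homotopic to the standard structure on $X$, a simple curve of degree $d$ and genus $g$ satisfies $2g\le(d-1)(d-2)$, with equality exactly when it is embedded.
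* **Transversality** [MS, Chapter 3; W, Chapter 2]. For a generic finite-dimensional family of almost complex structures, parametrized moduli spaces of tuples of distinct simple curves are smooth of the expected dimension. In $X$, a curve of degree $d$ and genus $g$ contributes $6d+2g-2$ to this dimension.
* **Gromov's count** [G, T]. For generic $\omega$-tame $J$, an odd number of embedded degree $d$ curves pass through $d(d+3)/2$ generic points of $X$.

### 3.2. Curves that choose their almost complex structure

Let $(J_z,\sigma_z,\beta_z)$ be a smooth, uniformly bounded family indexed by $z=(\tau,\theta)\in[0,1]\times\mathbb R^n$. Here $J_z$ is an almost complex structure on $X$, $\sigma_z$ is a 2-form that need not be closed, and $\beta_z$ is an $\mathbb R^n$-valued 2-form. Assume that:

* $\sigma_z(v,J_zv)\ge c|v|^2$ for a constant $c>0$;
* at $\tau=0$ the data are independent of $\theta$, and $\sigma_z=\omega$.

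Fix $d\ge1$ and put $k=d(d+3)/2$. A *solution* is a pair $(z,C)$, where $C$ is a $J_z$-cycle of degree $d$ with connected support and
$$\theta=\int_C\beta_z.\tag{2}$$
Its *energy* is $\int_C\sigma_z$.

**Lemma 3.2.** *Let $A>d$, and suppose that no solution has energy exactly $A$. Then through any $k$ points of $X$ there is a solution with $\tau=1$ and energy less than $A$.*

*Proof.* Let $C=\sum m_iC_i$ be connected of degree $d$, with components of degrees $d_i$ and genera $g_i$. If two components meet, then $d_id_j>0$. By connectedness all the $d_i$ have the same sign, so they are positive. The number of components and their genera are therefore bounded in terms of $d$.

An energy bound controls the area, and by (2) it controls $\theta$. Hence solutions of energy at most $A$ form a compact set, under convergence of currents and Hausdorff convergence of supports.

We will perturb the family $J_z$, keeping it independent of $\theta$ at $\tau=0$. We will also move the $k$ points and replace (2) by $\theta-\int_C\beta_z=y$, with $y$ small. The compactness just proved applies equally to sequences of perturbations tending to zero. So sufficiently small perturbations have no solution of energy $A$, and it suffices to prove the conclusion for arbitrarily small perturbations.

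Choose the structure at $\tau=0$ generically, and then the family generically. For each choice of $(m_i,d_i,g_i)$ with $d_i>0$ and $\sum m_id_i=d$, consider the space of tuples $(z,C_1,C_2,\dots)$ with $k$ marked points on their domains. It is a manifold, with boundary over $\tau\in\{0,1\}$. If nonempty, it has dimension
$$n+1+2k+\sum_i(6d_i+2g_i-2)\ \le\ n+1+2k+\sum_i d_i(d_i+3)\ \le\ n+1+4k.$$
Equality throughout holds only for a single embedded curve of multiplicity one. In every other case the dimension is at most $n-1+4k$, by parity.

Map each of these manifolds to $\mathbb R^n\times X^k$ by $\theta-\int_C\beta_z$ and evaluation at the marked points. By Sard's theorem, choose a common regular value $(y,x_1,\dots,x_k)$ of these maps and of their boundary restrictions, with $y$ small and the $x_i$ distinct and near the given points. The target has dimension $n+4k$. Hence every perturbed solution through the $x_i$ is embedded of multiplicity one, and these solutions form a one-manifold.

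The part with energy less than $A$ is compact. Indeed, a limit of such solutions is again such a solution. It is therefore embedded of the same genus, so no degeneration occurs and the convergence is smooth.

At $\tau=0$ every curve has energy $d<A$, and the equation determines $\theta$ uniquely from the curve. By Gromov's count there are an odd number of boundary points over $\tau=0$. So there is a boundary point over $\tau=1$. ∎

### 3.3. One block of the neck

Assume the hypotheses of Proposition 3.1. Choose translation-invariant almost complex structures $J^{e,t}$ on $\mathbb R\times Y$, depending smoothly on $(e,t)\in[0,\delta]\times[0,1]$, as follows. With $s$ the coordinate on $\mathbb R$, we require that $J^{e,t}\partial_s=R_{e+tf}$, and that $J^{e,t}$ preserves $\ker\alpha_{e+tf}$ and is compatible with $\omega_{e+tf}$ there. Fix a smooth nondecreasing function $\rho$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.

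A *block* is $[0,1]\times Y$ together with parameters $0\le e\le e+h\le\delta$ and $0\le w\le t\le1$. On it we set
$$\varphi_s=e+hs+(t-w\rho(s))f,\qquad J|_{\{s\}\times Y}=J^{\,e+hs,\;t-w\rho(s)}.$$
The set of parameters is compact. Regard $\omega_{\varphi_s}$ and $\alpha_{\varphi_s}$ as forms on the block with no $ds$ component. For a $J$-curve $u$ in the block put
$$\operatorname{Hor}(u)=\int_u\omega_{\varphi_s},\qquad \operatorname{Ver}(u)=\int_u ds\wedge\alpha_{\varphi_s},\qquad F(u)=\int_u\rho'(s)f\,ds\wedge\alpha_{\varphi_s}.$$
The first two integrands are nonnegative on $u$. Their sum is the area form of an almost Hermitian metric.

**Lemma 3.3.** *Given $B$ and $G$, there is $\eta>0$ with the following property. Let $u$ be a proper $J$-curve in the interior of any block, with no constant components and total genus at most $G$. If $\operatorname{Ver}(u)\le B$ and $\operatorname{Hor}(u)\le\eta$, then $F(u)\le1/2$.*

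*Proof.* Otherwise there is a sequence of blocks and curves with bounded area and genus, with $\operatorname{Hor}\to0$ and $F>1/2$. We may assume that the block parameters converge. Cut the curves at common regular values of $s$ near $0$ and $1$, and apply compactness. Over a neighbourhood of $[1/3,2/3]\times Y$ we obtain a limit curve $u$ with $\operatorname{Hor}(u)=0$ and $F(u)\ge1/2$.

Since $\operatorname{Hor}(u)=0$, the curve is everywhere tangent to $\langle\partial_s,R_{\varphi_s}\rangle$. So for a regular value $s$, its slice $\Gamma_s$ is a finite union of circles, each covering a periodic orbit of $R_{\varphi_s}$. Orient them by $R_{\varphi_s}$. As $ds\wedge\alpha_{\varphi_s}\ge0$ on $u$, the coarea formula and (1) give
$$F(u)=\int\rho'(s)\Big(\int_{\Gamma_s}f\,\alpha_{\varphi_s}\Big)ds\le0,$$
a contradiction. ∎

### 3.4. Proof of Proposition 3.1

Suppose that $\operatorname{vol}X_f>\operatorname{vol}X_0$.

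**Step 1: constants.** Decrease $\delta$ so that the abstract disjoint union $\operatorname{int}X_f\sqcup(X\setminus X_\delta)$ has volume greater than $1/2$. A ball of radius $R$ has capacity $a=\pi R^2$ and volume $a^2/2$. By the Darboux and Vitali theorems, this union contains finitely many disjoint closed symplectic balls whose capacities $a_i$ satisfy $\bar a:=(\sum a_i^2)^{1/2}>1$.

Put $\nu_i=\lfloor da_i/\bar a\rfloor-1$. Then $\sum\nu_ia_i\ge d\bar a-2\sum a_i$. Fix $d$ so large that all $\nu_i\geq1$ and
$$\sum_i\nu_ia_i>A:=d+2.\tag{3}$$
We also have $\sum\nu_i(\nu_i+1)/2\le d^2/2\le k$, where $k=d(d+3)/2$.

Take $\eta$ from Lemma 3.3 with $B=A/\delta$ and $G=d^2$. Choose $n\ge2$ with $A/n\le\eta$, and put $h=\delta/n$. For $\theta=(\theta_0,\dots,\theta_{n-1})\in\mathbb R^n$ define
$$w_j(\theta)=\frac{\exp(-M\theta_j)}{\sum_l\exp(-M\theta_l)},\qquad M=2\log n.$$
We have $\theta_j-\min_l\theta_l\le-M^{-1}\log w_j$ and $-\sum w_j\log w_j\le\log n$. Therefore
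$$\sum_jw_j(\theta)\,\theta_j\le\min_j\theta_j+\tfrac12.\tag{4}$$

**Step 2: the family.** Identify the *neck* $[0,\delta]\times Y\subset X$ with $[0,n]\times Y$ by $r=hs$. For $z=(\tau,\theta)$ put
$$t_z(s)=\tau\Big(1-\sum_jw_j(\theta)\rho(s-j)\Big),\qquad\varphi_s=hs+t_z(s)f.$$
Each $[j,j+1]\times Y$ is then a block.

Let $\Psi_\tau$ be the flow of a suitable cutoff of $f\partial_r$, so that $\Psi_\tau(r,y)=(r+\tau f(y),y)$ for $r$ near $0$ and $\Psi_\tau(X_0)=X_{\tau f}$. Define $\Phi_z:X\to X$ by
$$\Phi_z=\Psi_\tau\ \text{ on }X_0,\qquad \Phi_z(s,y)=(\varphi_s(y),y)\ \text{ on the neck},\qquad\Phi_z=\mathrm{id}\ \text{ outside }X_\delta.$$
The middle formula uses the coordinates $(r,y)$ on the target. The map $\Phi_z$ is smooth and homotopic to the identity, though generally not injective. So $\Omega_z=\Phi_z^*\omega$ is closed and cohomologous to $\omega$. Off the neck it is symplectic and independent of $\theta$. On the neck,
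$$\Omega_z=\omega_{\varphi_s}+(h+t_z'(s)f)\,ds\wedge\alpha_{\varphi_s}.$$

Define
$$\beta_{z,j}=\rho'(s-j)f\,ds\wedge\alpha_{\varphi_s},\qquad\sigma_z=\Omega_z+\tau\sum_jw_j(\theta)\beta_{z,j},\tag{5}$$
where $\beta_{z,j}$ is extended by zero outside the neck. On the neck, $\sigma_z=\omega_{\varphi_s}+h\,ds\wedge\alpha_{\varphi_s}$, and this form is compatible with $J_z:=J^{hs,\,t_z(s)}$.

Near both ends of the neck, $J_z$ is independent of $\theta$. The space of compatible complex structures is contractible, so we can extend $J_z$ to $X$, compatibly with $\sigma_z$ and independently of $\theta$ off the neck. At $\tau=1$ the complement of the neck is symplectomorphic to $\operatorname{int}X_f\sqcup(X\setminus X_\delta)$, so it contains the balls of Step 1. We choose the extension to be the standard complex structure on these balls when $\tau=1$.

All the data depend on $\theta$ only through $w(\theta)$, and they are defined on the whole closed simplex of weights. So the uniformity assumptions of §3.2 hold.

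**Step 3: the energy gap.** Let $(z,C)$ be a solution of energy at most $A$. In at least one block, say the $j$-th, we have $\operatorname{Hor}+h\operatorname{Ver}\le A/n$. There $\operatorname{Hor}\le\eta$ and $\operatorname{Ver}\le A/\delta$.

Represent multiplicities by repeated copies of the domains. The total genus is then at most $d^2$. By (2) and Lemma 3.3, $\theta_j\le1/2$. Now (2), (4) and (5) give
$$\int_C\sigma_z=d+\tau\sum_lw_l(\theta)\theta_l\le d+1<A.$$
Thus no solution has energy $A$, and Lemma 3.2 applies.

**Step 4: the contradiction.** In the standard complex coordinates of the $i$-th ball, take the $\nu_i(\nu_i+1)/2$ points
$$(\lambda b_1,\lambda b_2),\qquad b_1,b_2\in\mathbb Z_{\ge0},\quad b_1+b_2<\nu_i,$$
where $\lambda>0$ is small. There are at most $k$ points in total. By Lemma 3.2 they lie on a solution $C_\lambda$ with $\tau=1$ and energy less than $A$. Along a sequence $\lambda\to0$ these converge to a solution $C$ of energy at most $A$.

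In each ball, $C_\lambda$ and $C$ are effective analytic divisors. In suitable linear coordinates, choose a small polydisc $\Delta'\times\Delta''$ about the centre such that $C$ misses $\overline{\Delta'}\times\partial\Delta''$. For small $\lambda$, so does $C_\lambda$. The divisors are then defined in this polydisc by monic Weierstrass polynomials $P_\lambda$ and $P$, and $P_\lambda\to P$ locally uniformly.

In the original coordinates, all forward difference quotients of $P_\lambda$ at $0$ of step $\lambda$ and order less than $\nu_i$ vanish. They converge to the corresponding derivatives of $P$. So $C$ has multiplicity at least $\nu_i$ at the centre. By Lelong's inequality, its area in this ball is at least $\nu_ia_i$.

The energy of $C$ is therefore at least $\sum\nu_ia_i$, contradicting (3). ∎

### 3.5. Proof of Theorem A

Let $m_\varphi$ be the probability measure proportional to $\alpha_\varphi\wedge\omega_\varphi$. For a periodic orbit $\gamma$ of $R_\varphi$, let $\mu_\gamma$ be its normalized time measure. For $u\in C^\infty(Y)$ and an integer $l\ge1$, let $\mathcal G_{u,l}$ be the set of $\varphi$ having a nondegenerate periodic orbit with
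$$\mu_\gamma(u)>m_\varphi(u)-1/l.$$
This set is open.

To show that it is dense, translate $r$ so that the function to be approximated is $0$, and shrink the tubular neighbourhood. A bounded subset of $\mathbb R^4$ embeds symplectically in $\mathbb{CP}^2$ after rescaling, so we may work in $X$. Put
$$f=\epsilon\big(u-m_0(u)+\tfrac1{2l}\big),\qquad\delta=\epsilon.$$
For small $\epsilon>0$,
$$\operatorname{vol}X_f-\operatorname{vol}X_0=\int_Yf\,\alpha_0\wedge\omega_0+O(\epsilon^2)>0.$$
By Proposition 3.1, some $\varphi=e+tf$ has a periodic orbit with $\mu_\gamma(f)>0$. For small $\epsilon$ this gives $\mu_\gamma(u)>m_\varphi(u)-1/l$. Lemma 2.1(a), with $Q$ a function on $Y$, makes $\gamma$ nondegenerate without changing $\mu_\gamma$. So $\mathcal G_{u,l}$ is dense.

Intersect the sets $\mathcal G_{u,l}$ over all $l$ and over a countable $C^0$-dense set of functions $u$. For $\varphi$ in this residual set, $\sup_\gamma\mu_\gamma(u)\ge m_\varphi(u)$ for every continuous $u$. By the Hahn–Banach theorem, $m_\varphi$ is a weak limit of convex combinations of the $\mu_\gamma$. This is equidistribution, since $\beta\wedge\omega_\varphi=\beta(R_\varphi)\,\alpha_\varphi\wedge\omega_\varphi$ for every 1-form $\beta$.

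Finally, let $H$ be proper on $\mathbb R^4$ and let $U$ be an open ball. After a small compactly supported perturbation, a component $Y$ of a regular level $H^{-1}(E)$ meets $U$. Choose a tubular neighbourhood on which $H=E+r$, and a cutoff $\chi(r)$ equal to $1$ near $0$. For small generic $\varphi$, the Hamiltonian $H-\chi(r)\varphi(y)$ has a periodic orbit through $U$. By Lemma 2.1(a) we can make it nondegenerate. So having a nondegenerate orbit through $U$ is an open and dense condition. Intersect over a countable base of balls. ∎

## 4. The volume principle for mechanical systems

We use the following properties of ECH spectral invariants; see [CGHR, Theorem 1.3] and [I1, §2.3]. For a cooriented contact structure on a closed connected three-manifold $Y$, there are functions $c_k$ of the contact form, and numbers $I_k\to\infty$, such that:

* $c_k(\lambda)$ is a finite sum of periods of Reeb orbits;
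* $c_k(a\lambda)=ac_k(\lambda)$ for constants $a>0$, and $c_k(e^f\lambda)\ge c_k(\lambda)$ for $f\ge0$;
* $c_k(\lambda)^2/I_k\to\int_Y\lambda\wedge d\lambda$.

**Proposition 4.1.** *Let $H_t=\frac12|p|_{g_t}^2+V_t$ be a smooth family on $T^*\Sigma$ for which $0$ is always a regular value. Suppose that, for every $t$, the function $\partial_tH_t$ has nonnegative time average on every periodic orbit in $\{H_t=0\}$. Then $\operatorname{vol}\{H_t\le0\}$ is nonincreasing.*

*Proof.* The statement is local in $t$. At a fixed parameter value, put $\Lambda=p\,dq-\kappa\,d\langle dV,p\rangle$. This is a primitive of $\omega$, and
$$\Lambda(X_H)=|p|^2+\kappa|dV|^2-\kappa\operatorname{Hess}V(p^\sharp,p^\sharp).$$
For small $\kappa>0$ this is positive on the zero level. So $\Lambda$ is a contact form on $\{H_t=0\}$ for $t$ in a small compact interval.

By Gray's theorem, choose parametrizations $\iota_t:Y\to\{H_t=0\}$ such that the forms $\lambda_t=\iota_t^*\Lambda$ have a common kernel. Stokes' theorem gives $\operatorname{vol}\{H_t\le0\}=\frac12\int_Y\lambda_t\wedge d\lambda_t$. On a periodic orbit, with Hamiltonian time $s$,
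$$\int_\gamma\partial_t\lambda_t=\int_\gamma\omega(\partial_t\iota_t,X_{H_t})\,ds=-\int_\gamma\partial_tH_t\,ds\le0.\tag{6}$$
It suffices to prove that each $c_k(\lambda_t)$ is nonincreasing, on each component of $Y$.

For generic $f\in C^\infty(Y)$, all simple orbits of $\lambda'_t=e^f\lambda_t$ are nondegenerate for almost every $t$. This is the usual parametric transversality argument. Varying $df$ along an arc of a simple orbit moves the return point in any transverse direction. So for generic $f$, the pairs $(t,\gamma)$ with $\gamma$ simple form a one-manifold. Now apply Sard's theorem to its projection to $t$.

Fix $k$ and $\eta>0$, and put $L=1+\max_tc_k(\lambda_t)$. Take such an $f$ sufficiently small. Then $c(t):=c_k(\lambda_t')\le L$. By (6) and the Arzelà–Ascoli theorem, every orbit of $\lambda_t'$ of period $T\le L$ satisfies $\int_\gamma\partial_t\lambda'_t\le\eta T$.

Monotonicity and scaling show that $c$ is Lipschitz. The nondegenerate simple orbits lie in countably many smooth families parametrized by $t$, and their periods have derivative $\int_\gamma\partial_t\lambda_t'$. So for almost every $t$, $c(t)$ equals one of countably many smooth functions $b(t)$, each a finite sum of such periods. Almost everywhere on $\{c=b\}$ we have $\dot c=\dot b\le\eta L$. Hence $\dot c\le\eta L$ almost everywhere. Let $f$ and $\eta$ tend to zero. ∎

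## 5. Closing orbits with an oscillating potential

Let $H=\frac12|p|^2+V$. For a function $\psi$ on an open subset of $\Sigma$, write $\dot\psi=X_H\psi=\langle d\psi,p\rangle$. Given a smooth function $b$ on $T^*\Sigma$, define on $\{\dot\psi\ne0\}$
$$b_1=b/\dot\psi,\qquad b_{j+1}=-(X_Hb_j)/\dot\psi.$$
A telescoping sum gives
$$X_H\Big(e^{iN\psi}\sum_{j=1}^M(iN)^{-j}b_j\Big)=b\,e^{iN\psi}+(iN)^{-M}e^{iN\psi}X_Hb_M.\tag{7}$$

Now take $b=a(q)$ real and compactly supported, and put
$$W=a\cos N\psi,\qquad S=a\sin N\psi.$$
Let $u$ be the real part of the function differentiated in (7). Its leading term is $S/(N\dot\psi)$. On any compact subset of $\{\dot\psi\neq0\}$, as $N\to\infty$,
$$\partial_qu=O(1),\qquad\partial_pu=-\frac{S\,d\psi^\sharp}{N\dot\psi^2}+O(N^{-2}).\tag{8}$$
Since $X_W=(NS\,d\psi+O(1))\cdot\partial_p$, we obtain
$$X_Hu=W+O(N^{-M}),\qquad X_Wu=-S^2\frac{|d\psi|^2}{\dot\psi^2}+O(N^{-1}).\tag{9}$$
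The function $u$ and all the errors vanish except over $\operatorname{supp}a$. We extend $u$ by zero over the complement of $\operatorname{supp}a$.

**Proposition 5.1.** *Let $0$ be a regular value of $H$, and let $U$ be an open neighbourhood of a point $(q_0,p_0)\in\{H=0\}$ with $p_0\ne0$. There are arbitrarily $C^\infty$-small potentials $P$, supported in any given neighbourhood of $q_0$, such that $H+P$ has a periodic orbit of energy $0$ meeting $U$.*

*Proof.* By reversibility, we may enlarge $U$ so that it is invariant under $p\mapsto-p$. Choose $\psi$ with $d\psi(q_0)\neq0$ and $\dot\psi(q_0,p_0)=0$. Over $q_0$ the zero level is a circle, on which $\dot\psi$ vanishes only at $\pm p_0$. Hence there are $\eta>0$ and a small closed disc $D$ about $q_0$, on which $V<0$ and $d\psi\ne0$, such that $\dot\psi$ does not vanish on the compact set
$$K=\{q\in D,\ |H|\le\eta\}\setminus U.$$

Choose $a,\chi\in C_c^\infty(\operatorname{int}D)$ with $a\not\equiv0$, $\chi\ge0$, and $\chi=1$ near $\operatorname{supp}a$. Choose $\kappa>0$ with $2\kappa|p|^2\le1$ on $K$. Fix any integer $\ell\ge3$, and put $\epsilon=N^{-\ell}$ and $M=\ell+1$. Consider
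$$H_t=H+tW-\kappa t^2S^2+t\epsilon N^{-1/2}\chi,\qquad0\le t\le\epsilon.$$
The potentials $H_t-H$ are supported in $D$ and are $O(1/N)$ in $C^{\ell-1}$. For large $N$, zero is a regular value of each $H_t$, and $\{H_t=0\}\subset\{|H|\le\eta\}$. Since $\ell$ is arbitrary, it suffices to show that, for all large $N$, some $H_t$ has a periodic orbit of energy $0$ meeting $U$.

Suppose not. Then over $D$ all periodic orbits in $\{H_t=0\}$ stay in $K$, so $u$ is smooth along them. By (8) and (9), on $K$ we have
$$\partial_tH_t-X_{H_t}u=tS^2\Big(\frac{|d\psi|^2}{\dot\psi^2}-2\kappa\Big)+\epsilon N^{-1/2}\chi+O(\epsilon/N).$$
The error is uniform in $t$ and is supported where $\chi=1$. The bracket is nonnegative, because $\dot\psi^2\le|d\psi|^2|p|^2$. So the right side is nonnegative for large $N$. Away from $D$ the left side vanishes.

The integral of $X_{H_t}u$ over a periodic orbit is zero. Thus Proposition 4.1 applies, and $\operatorname{vol}\{H_\epsilon\le0\}\le\operatorname{vol}\{H\le0\}$.

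On the other hand, the fibre of $\{H\le0\}$ over $q$ has area $2\pi\max(-V(q),0)$. Therefore
$$\operatorname{vol}\{H_\epsilon\le0\}-\operatorname{vol}\{H\le0\}=2\pi\int_D\big(-\epsilon W+\kappa\epsilon^2S^2-\epsilon^2N^{-1/2}\chi\big)\,dA.$$
Since $d\psi\ne0$, integration by parts shows that $\int W\,dA$ decays faster than any power of $N$, and that $\int S^2dA\to\frac12\int a^2dA$. The volume difference is thus $\pi\kappa\epsilon^2\big(\int a^2dA+o(1)\big)$. This is positive for large $N$, a contradiction. ∎

**Proof of Theorem C.** Absorb $E$ into $V$, so that $E=0$. Let $(U_i)$ be a countable base of $T^*\Sigma$. Let $\mathcal G_i$ be the union of two open sets of potentials:

* those with a nondegenerate periodic orbit of energy $0$ meeting $U_i$;
* the interior of the set of potentials whose zero level misses $U_i$.

Any nonempty open set of potentials either lies in the second set, or contains a $V$ whose zero level meets $U_i$. In the latter case, note that $H$ is a submersion on the dense set $\{p\ne0\}$. By Sard's theorem, after adding a small constant to $V$, the zero level is regular and meets $U_i\cap\{p\ne0\}$. Proposition 5.1 and Lemma 2.1(b) then give a nearby potential in the first set. So $\mathcal G_i$ is dense.

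For $V\in\bigcap_i\mathcal G_i$, periodic orbits are dense in the zero level. Intersecting the corresponding residual sets over all rational energies gives density in $T^*\Sigma$. ∎

**Proof of Theorem B.** If $V<0$, the zero level of $\frac12|p|_g^2+V$ is the unit cotangent bundle of the metric $-2Vg$, and its orbits are the reparametrized geodesics of that metric. So Theorem C, restricted to negative potentials, gives the statement about conformal classes.

For any nonempty open cone in $T^*\Sigma\setminus0$, the metrics with a nondegenerate closed geodesic meeting it form an open set. This set is dense by Proposition 5.1 and Lemma 2.1(b). A countable base of cones gives the statement about generic metrics.

Given $g$ and $v$, we can therefore find metrics $g_j\to g$ and vectors $v_j\to v$ tangent to closed $g_j$-geodesics. Choose diffeomorphisms $\phi_j\to\mathrm{id}$ in $C^\infty$ with $d\phi_j(v)=v_j$, by cutting off affine maps in a chart. Then $\phi_j^*g_j\to g$, and $v$ is tangent to a closed geodesic of $\phi_j^*g_j$. ∎

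## 6. Surfaces in $\mathbb R^3$

We prove Theorem D. For an immersion $x$, let $g_x$ be the induced metric, let $H_x=\frac12(|p|^2-1)$, and let $m_x$ be the normalized Liouville measure on $\{H_x=0\}$. Write $v=p^\sharp$. Let $\mathbf n$ be a local unit normal and $\mathrm{II}=\partial^2x\cdot\mathbf n$ the second fundamental form. A normal variation $h\mathbf n$ changes $g_x$ to first order by $-2h\,\mathrm{II}$, and $H_x$ by $h\,\mathrm{II}(v,v)$.

Let $\mathcal U$ be a nonempty open set of immersions, and let $U=-U$ be a nonempty open cone in $T^*\Sigma\setminus0$. By Baire's theorem, it suffices to find $x\in\mathcal U$ with a nondegenerate closed geodesic meeting $U$. Shrinking both sets, we may assume that $U$ lies over a coordinate disc and that, for one choice of normal, $\mathrm{II}(v,v)>0$ on $U$ for all $x\in\mathcal U$.

A closed geodesic meeting $U$ becomes nondegenerate for $x+sQ\mathbf n$, with $Q$ as in §2(b) supported near an arc along which the orbit lies in $U$. Indeed, along the orbit the 2-jet of the Hamiltonian changes by that of $sQ\,\mathrm{II}(v,v)$, so Lemma 2.1 applies. Suppose, therefore, that no $x\in\mathcal U$ has a closed geodesic meeting $U$.

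Shrink $\mathcal U$ again. Choose a small closed disc $D$ and three linear coordinate functions $\psi_1,\psi_2,\psi_3$, with pairwise nonproportional differentials, such that for every $x\in\mathcal U$ each $\dot\psi_i$ is nonzero on
$$K_x=\{q\in D,\ |H_x|\le\tfrac14\}\setminus U.$$
To achieve this, take all three kernels close to one velocity direction belonging to $U$. Let $\mathcal M_x$ be the compact convex set of invariant probability measures supported in $\{H_x=0\}\setminus U$. It is nonempty, since closed geodesics exist.

In Steps 2 and 3 we put $\epsilon=N^{-\ell}$, where $\ell\ge4$ is fixed so large that the perturbed immersions $x_N$ lie in $\mathcal U$ for large $N$. We use (7) with $M=\ell+1$.

**Step 1.** *For each $x\in\mathcal U$ there is $\mu\in\mathcal M_x$ such that*
$$\int h\,\mathrm{II}(v,v)\,d(\mu-m_x)=0\quad\text{for all }h\in C_c^\infty(\operatorname{int}D).\tag{10}$$

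Otherwise, by compactness, finitely many of these equations have no common solution. Finite-dimensional separation then gives $h$ and $c\in\mathbb R$ with
$$\int h\,\mathrm{II}(v,v)\,d\mu>c>\int h\,\mathrm{II}(v,v)\,dm_x\qquad\text{for all }\mu\in\mathcal M_x.$$
Put $H_t=H_{x+th\mathbf n}-ct$. As $t\to0$, every limit of periodic orbit measures on $\{H_t=0\}$ belongs to $\mathcal M_x$. So for small $t$, the function $\partial_tH_t$ has positive average on all these orbits. But $\int\partial_tH_t|_{t=0}\,dm_x<0$, so the enclosed volume increases. This contradicts Proposition 4.1.

**Step 2.** *For each $x\in\mathcal U$ there is $\mu\in\mathcal M_x$ whose projection to $\operatorname{int}D$ equals that of $m_x$.*

The tensors $a^2d\psi_i^2$, with $a\in C_c^\infty(\operatorname{int}D)$, span all symmetric 2-tensors compactly supported in $\operatorname{int}D$. In particular their span contains every compactly supported multiple of $g_x$. By compactness, it suffices to solve finitely many equations
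$$\int a_j^2\dot\phi_j^2\,d(\mu-m_x)=0,\qquad\phi_j=L^j\psi_{i(j)}.\tag{11}$$
Here we choose the constant $L$ so large that each phase $\phi$ among $\phi_j$, $2\phi_j$ and $\phi_j\pm\phi_l$ (for $j\ne l$) has $\dot\phi\ne0$ on $K_x$ and $d\phi\ne0$ on $D$.

Put $W_j=a_j\cos N\phi_j$ and $x_N=x+\epsilon\sum_jW_j\mathbf n$. Then $g_{x_N}-g_x$ is $O(\epsilon)$ in $C^0$ and $O(\epsilon N)$ in $C^1$, and
$$\mathrm{II}_{x_N}=\mathrm{II}_x-\epsilon N^2\sum_lW_l\,d\phi_l^2+O(\epsilon N).\tag{12}$$

Let $\mu_N\in\mathcal M_{x_N}$ satisfy (10) for $x_N$. For each phase $\phi$ above, and each fixed smooth $b$ supported over a compact subset of $\operatorname{int}D$,
$$\int b\,e^{iN\phi}\,d(\mu_N-m_{x_N})=O(\epsilon N).\tag{13}$$
For $\mu_N$ this follows from (7) and invariance. Indeed, the function differentiated in (7) is bounded in $C^1$, and the two Hamiltonian vector fields differ by $O(\epsilon N)$. For $m_{x_N}$, replacing it by $m_x$ costs $O(\epsilon)$, and we then integrate by parts on $D$.

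Insert (12) into (10) with $h=W_j$. Expand the products of cosines, use (13), and divide by $\epsilon N^2$. The result is
$$\int a_j^2\dot\phi_j^2\,d(\mu_N-m_{x_N})=O(1/N).$$
Any weak limit of the $\mu_N$ belongs to $\mathcal M_x$ and satisfies (11).

**Step 3.** Fix $x\in\mathcal U$, write $g=g_x$, and take $\psi=\psi_1$. Define $W$, $S$ and $u$ as in §5, with $0\not\equiv a\in C_c^\infty(\operatorname{int}D)$. Since $\mathrm{II}$ is positive on $\ker d\psi$ over $D$, we can write
$$\mathrm{II}=\kappa g+d\psi\otimes\zeta+\zeta\otimes d\psi,$$
with a function $\kappa>0$ and a 1-form $\zeta$. Put
$$x_N=x+\epsilon\Big(\frac W\kappa\,\mathbf n+dx(Z)\Big),\qquad Z=\frac{2S}{N\kappa}\,\zeta^\sharp.$$

The first variation of the metric is $-2(W/\kappa)\mathrm{II}+\mathcal L_Zg$, in which the leading terms involving $\zeta$ cancel. Hence
$$g_{x_N}=(1-2\epsilon W)g+r_N,\qquad H_{x_N}=H_x+\epsilon W|p|^2+R_N.$$
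The coefficients of the quadratic forms $r_N$ and $R_N$ are $O(\epsilon/N)$, and their first derivatives are $O(\epsilon)$. By (8), $X_{R_N}u=O(\epsilon/N)$.

We have $X_{W|p|^2}=|p|^2X_W+2WX_{H_x}$. So (9) and the Cauchy–Schwarz inequality give, on $K_x$,
$$X_{H_{x_N}}u\le W+2\epsilon W^2-\epsilon S^2+O(\epsilon/N).$$

Integrate this against the measure that Step 2 provides for $x_N$. The left side integrates to zero. Over $\operatorname{int}D$ the measure projects to the normalized area of $g_{x_N}$, whose area element is $(1-2\epsilon W+O(\epsilon/N))\,dA_g$. The $W^2$ terms cancel, and we get
$$0\le\int W\,dA_g-\epsilon\int S^2dA_g+O(\epsilon/N)=-\frac\epsilon2\int a^2dA_g+O(\epsilon/N).$$
This is false for large $N$, which proves Theorem D. ∎
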